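\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Langevin dynamics of the continuum directed random polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the equilibrium dynamics of an elastic string in a white noise
potential as the scaling limit of lattice dynamics, and prove that it is an
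ergodic diffusion, reversible for the continuum directed random polymer. The
proof treats the low frequencies of the string as a frozen parameter and covers
the whole subcritical range of Riesz potentials.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to give a meaning to the equation
\begin{equation}\label{eq:main}
 \partial_t u=\partial_x^2u+\beta\,(\nabla_y\xi)(x,u(t,x))+\sqrt2\,\dot W,
 \qquad u(t,0)=u(t,1)=0,
\end{equation}
where $x\in[0,1]$, $\beta\in\R$ and $\dot W$ is a space--time white noise. In
the basic example $u$ is scalar and the potential $\xi(x,y)$ is an independent
white noise on $[0,1]\times\R$. This is the quenched Edwards--Wilkinson
equation at positive temperature with uncorrelated random bond disorder, the
standard model of an elastic line in a random medium~\cite{CGL}. Formally it is
the Langevin equation of the continuum directed random polymer of Alberts,
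Khanin and Quastel~\cite{AKQ1}, whose free energy solves the KPZ equation. The
force is a distribution in both of its arguments, and it has to be evaluated
along a curve which is no smoother than a Brownian path. As far as we know, no
construction of this dynamics was available.

The method applies to strings with values in $\R^d$ and to centred Gaussian
potentials with covariance $\delta(x-x')R(y-y')$, where $R$ is a non-negative
measure with a non-negative spectral measure $\fm$ such that, for some
$\alpha\in(0,2)$,
\begin{equation}\label{eq:R}
 R(y)=\int_{\R^d}e^{i\omega\cdot y}\,\fm(\dd\omega),\qquad
 \fm(|\omega|\le r)\le Cr^\alpha\quad\text{for }r\ge1 .
\end{equation}
White noise corresponds to $d=\alpha=1$. Other examples are the Riesz kernels
$R(y)=|y|^{-\alpha}$ with $\alpha<\min(2,d)$. In these examples the rescaling
$\ell^{-1/2}u(\ell^2t,\ell x)$ turns $\beta$ into $\beta\ell^{(2-\alpha)/4}$,
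so that $\alpha<2$ is exactly the condition of subcriticality.

We regularise~\eqref{eq:main} on a lattice. Let $H=L^2([0,1];\R^d)$ and let
$H_n\subset H$ consist of the combinations of $\sin(\pi jx)$, $1\le j<n$. An
element of $H_n$ is determined by its values $u_k=u(k/n)$, and
$|u|^2=n^{-1}\sum_k|u_k|^2$. Write $P_n$ for the projection on $H_n$ and
$(A_nu)_k=n^2(2u_k-u_{k+1}-u_{k-1})$. Take an even probability density
$\psi\in C_c^\infty(\R^d)$ and any sequence $\varepsilon=\varepsilon_n\to0$
with $n^{-1/2}\le\varepsilon_n\le1$. Put
$\psi_\varepsilon=\varepsilon^{-d}\psi(\cdot/\varepsilon)$ and
\[
 V_k(y)=\xi\big(\mathbf 1_{((k-1)/n,\,k/n]}\otimes\psi_\varepsilon(\cdot-y)\big),
 \qquad 1\le k\le n .
\]
These are independent smooth stationary fields with covariance
$n^{-1}R_\varepsilon$, where $R_\varepsilon=R*\psi_\varepsilon*\psi_\varepsilon$.
With $W$ a cylindrical Wiener process on $H$, the lattice equation is
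\begin{equation}\label{eq:lattice}
 \dd u_k=\big[-(A_nu)_k+\beta n\nabla V_k(u_k)\big]\dd t+\sqrt2\,\dd(P_nW)_k,
 \qquad 0<k<n .
\end{equation}
It is reversible for the polymer measure $\mu_n=Z_n^{-1}\rho_n\gamma_n$, where
$Z_n$ is the normalising constant and
\begin{equation}\label{eq:rho}
 \gamma_n=\mathcal N(0,A_n^{-1}),\qquad
 \rho_n(u)=\prod_{k=1}^n\exp\Big(\beta V_k(u_k)-\frac{\beta^2R_\varepsilon(0)}{2n}\Big).
\end{equation}
For white noise and $\varepsilon=n^{-1/2}$ this is the intermediate disorder
scaling of~\cite{AKQ2}. Finally, let $\cC$ be the set of functions
$f\circ P_n$ with $n\ge2$ and $f\in C_b^\infty(H_n)$.

\begin{theorem}\label{th:main}
Assume~\eqref{eq:R} and let $\beta\in\R$. Let $\bP_n$ be the law, given $\xi$,
of the pair $(u,W)$, where $u$ solves~\eqref{eq:lattice} with initial law
$\mu_n$. Then $\mu_n$ and $\bP_n$ converge weakly, in probability, to random
probability measures $\mu$ and $\bP$ which do not depend on $\psi$ or on
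$(\varepsilon_n)$. For almost every $\xi$ the following holds.
\begin{enumerate}
\item[(i)] The form $\int|\nabla F|^2\dd\mu$, $F\in\cC$, is closable in
$L^2(\mu)$. Under $\bP$ the field $u$ is continuous in $(t,x)$, and it is the
stationary reversible Markov process associated with the closure.
\item[(ii)] Under $\bP$, $W$ is a cylindrical Wiener process in the completed
filtration of $u$. For every $g\in\bigcup_nH_n$ the process
\[
 \mathcal A_t(g)=\langle u(t)-u(0),g\rangle-\int_0^t\langle u(t'),g''\rangle\dd t'
 -\sqrt2\langle W_t,g\rangle
\]
has zero quadratic variation along uniform partitions.
\item[(iii)] The process $u$ is ergodic.
\end{enumerate}
\end{theorem}

For white noise, $\mu$ is the continuum directed random polymer with pinned
ends. By~\eqref{eq:lattice}, $\mathcal A_t(g)$ is the limit in law, jointly
with $(u,W)$, of the integrated force
$\beta\int_0^t\sum_k\nabla V_k(u_k)\cdot g_k$. This is the sense in which $u$
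solves~\eqref{eq:main}. No counterterm and no change of time are needed. In
particular the small scales of the potential neither pin the string nor reduce
its mobility. The theorem concerns the dynamics at equilibrium: we make no
claim about deterministic initial conditions or pathwise uniqueness.

Our approach resembles the parametric Ansatz of Furlan and
Gubinelli~\cite{FG}, itself inspired by Otto and Weber~\cite{OW}. One replaces
the solution inside the coefficients by a parameter $\eta$ and does all the
stochastic analysis on the resulting \emph{template} problem. Then, at each
frequency, one substitutes for $\eta$ the part of the solution which lives at
lower frequencies. For~\eqref{eq:main} the template of~\cite{FG} would be
$\vartheta(\eta)=\beta(-\partial_x^2)^{-1}\nabla_y\xi(\cdot,\eta)$. It is only
a distribution in $\eta$, so nothing can be substituted in it. We
keep the thermal fluctuations below the length $\sqrt s$ inside our template,
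which is the measure
\begin{equation}\label{eq:template}
 \nu_s^\eta(\dd\zeta)\propto\rho_n(\eta+\zeta)\,\gamma_{n,s}(\dd\zeta),\qquad
 \gamma_{n,s}=\mathcal N\big(0,(A_n+1/s)^{-1}\big).
\end{equation}
It is smooth in the frozen profile $\eta\in H_n$, and its law does not depend
on $\eta$. It also has a mass gap, which lets us show that its covariance is
close to the Gaussian one when $s$ is small.

We then substitute for $\eta$ the low frequency part of the string. The
covariance of the template turns out to control the derivative in $s$ of the
variational problem which defines the resolvent. Integrating in $s$, we find
that the resolvent of~\eqref{eq:lattice} is close in energy to a function whose
first two derivatives are bounded independently of $n$. For such functions weak
convergence of $\mu_n$ is enough to pass to the limit.

Three groups of earlier results are close to Theorem~\ref{th:main}.
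\begin{itemize}
\item Noises of the form $\xi(u(t,x),x)$ are treated in~\cite[Section~7]{FG},
under the assumption that they are smooth in the first argument. Pathwise
theories, including the later one of Gerencs\'er and Hairer~\cite{GH}, expand
the coefficients in the solution and need regularity of this kind.
\item For the stochastic heat equation with a drift $b(u)$ of H\"older--Besov
regularity $\sigma$, Athreya, Butkovsky, L\^e and Mytnik~\cite{ABLM} prove
strong well-posedness for $\sigma>-1$, and Butkovsky and Mytnik~\cite{BM} prove
weak uniqueness for $\sigma>-3/2$. These results allow deterministic initial
conditions. By scaling, however, the force in~\eqref{eq:main} corresponds to
$\sigma=-2-\alpha/2$. This is $-5/2$ for white noise, and it approaches the
critical value $-3$ as $\alpha\to2$. The recent uniqueness
theorems~\cite{ABGS,Han} concern coefficients which are functions.
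\item Convergence of the reversible measures is known to imply convergence of
the dynamics for log-concave measures, by Ambrosio, Savar\'e and
Zambotti~\cite{ASZ}, and for certain bounded perturbations of such
measures~\cite{BZ,GW}. Our measures are not log-concave, and the continuum
polymer is singular with respect to Brownian motion~\cite{AKQ1}.
\end{itemize}

Several of our tools are borrowed. The measures~\eqref{eq:template} are those
of Eldan's stochastic localisation~\cite{El,CE} and of the Polchinski flow.
Bauerschmidt and Bodineau~\cite{BB} derive log-Sobolev inequalities from bounds
on their covariance which are uniform in $\eta$; see also~\cite{BBD}. Klartag
and Putterman~\cite{KP} follow the spectrum of a log-concave measure along the
heat flow, and Lemma~\ref{l:derivative} is a relative of their computation. We
only have bounds for typical $\eta$, and we make up for this with an $L^4$
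gradient estimate of a type familiar from $\Gamma$-calculus~\cite{AMS}.
Convergence in varying $L^2$ spaces is understood as in Kuwae and
Shioya~\cite{KS}. Describing a singular drift as a process of zero quadratic
variation goes back to Fukushima~\cite{FOT} and to energy
solutions~\cite{GJ}. The proof of ergodicity uses Shamov's characterisation of
multiplicative chaos by Cameron--Martin shifts~\cite{Sh}.

Sections~\ref{s:frozen} to~\ref{s:wp} are deterministic.
Section~\ref{s:frozen} describes the substitution in the template and defines a
class of admissible measures. Section~\ref{s:apriori} contains the a priori
estimates, and Section~\ref{s:wp} shows that on this class the dynamics depends
continuously on the measure. In Section~\ref{s:stoch} we prove that the polymer
measures converge and are admissible. Section~\ref{s:erg} is devoted to
ergodicity, and Appendix~\ref{app} to a lemma on products of operators.

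\medskip
\paragraph{Notations}
We fix $\kappa=(2-\alpha)/16$. The symbols $\PP,\EE$ refer to $\xi$, and $\E$
to all other variables. Gradients are taken in $H$ or $H_n$, and functions on
$H_n$ are extended to $H$ through $P_n$. We write
$\cE_\nu(F)=\int|\nabla F|^2\dd\nu$. Elements of $\bigcup_nH_n$ are called
trigonometric polynomials. The sines diagonalise $A_n$, with eigenvalues
$4n^2\sin^2(\pi j/2n)\in[4j^2,\pi^2j^2]$. Hence $\gamma_n$ converges in
$C([0,1];\R^d)$ to the law $\gamma$ of the Brownian bridge, and every moment of
$\|u\|_{C^{1/3}}$ under $\gamma_n$ is bounded in $n$. Under $\gamma_n$ the
values $(u_k)$ are those of a Brownian bridge. The laws $\bP_n$ live on
$C(\R_+\times[0,1];\R^d)\times C(\R_+;\R^d)^{\mathbb N}$, with $W$ identified
with its sine coefficients. Constants in $\lesssim$ never depend on $n$.

\section{Frozen profiles}\label{s:frozen}

Let $\nu$ be a probability measure on $H_n$ with a smooth positive density, and
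define $\nu_s^\eta$ by~\eqref{eq:template} with $\dd\nu/\dd\gamma_n$ in place of
$\rho_n$. Let $\Gamma_s(\eta)$ be its covariance operator. We measure the
distance from the Gaussian case in operator norm:
\[
 \Theta_s(\eta)=\big\|s^{-1}\Gamma_s(\eta)-(1+sA_n)^{-1}\big\|,\qquad 0<s\le1 .
\]
To modulate the parameter, take $u$ with law $\nu$ and an independent standard
Gaussian vector $N$ in $H_n$, and set
\begin{equation}\label{eq:eta}
 Y=u+\sqrt s\,N,\qquad \eta_s=(1+sA_n)^{-1}Y .
\end{equation}
If $\nu=\gamma_n$, then $u-\eta_s$ has law $\gamma_{n,s}$ and is independent of
$Y$. For general $\nu$, Bayes' formula then shows that the conditional law of
$u-\eta_s$ given $Y$ is $\nu_s^{\eta_s}$. From now on $\Gamma_s$ and $\Theta_s$
are evaluated at $\eta_s$ and regarded as functions of $Y$. Note that
\begin{equation}\label{eq:crude}
 \Theta_s\le1+s^{-1}\E\big[|u|^2\,\big|\,Y\big].
\end{equation}
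Let $p_s$ be the Lebesgue density of $Y$, and let $\|\cdot\|_q$ denote the norm
of $L^q(p_s)$.

\begin{definition}\label{d:adm}
Put $r_s=\|(\Theta_s-s^\kappa)_+\|_2$. The measure $\nu$ is
\emph{$K$-admissible} if
\[
 \mathsf K(\nu):=\int\|u\|_{C^{1/3}}^{12}\,\nu(\dd u)+\int_0^1s^{-4}r_s^2\,\dd s\le K .
\]
\end{definition}

Until the end of Section~\ref{s:apriori}, $\nu$ is $K$-admissible, $G\in\cC$ is
fixed, and $n$ is so large that $G=G\circ P_n$. Constants may depend on $K$ and
$G$. We set
\[
 S=\nabla\log p_s,\qquad \Omega_s=s^{\kappa-1}+s^{-2}r_s^2 .
\]
By~\eqref{eq:crude}, $\Omega$ is locally bounded on $(0,1]$. By admissibility,
\begin{equation}\label{eq:Omega}
 \int_0^s\Omega_{s'}\,\dd s'\lesssim s^\kappa .
\end{equation}

\begin{lemma}\label{l:score}
We have $\nabla^2\log p_s\le s^{\kappa-1}+\mathsf k$, where $\mathsf k\ge0$ is
a function with $\|\mathsf k\|_2^2\le\Omega_s$. Moreover
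$\|\langle S,\nabla G\rangle\|_2^2\lesssim\Omega_s$.
\end{lemma}

\begin{proof}
Differentiation of the Gaussian convolution gives
\[
 S=-s^{-1/2}\E[N|Y],\qquad \nabla^2\log p_s=s^{-2}\Gamma_s-s^{-1},
\]
and both belong to $L^2(p_s)$. Thus $\nabla^2\log p_s\le\Theta_s/s$, and we
take $\mathsf k=(\Theta_s-s^\kappa)_+/s$. If $e$ is a unit eigenvector of $A_n$
with eigenvalue $a$, then
\[
 \|\langle S,e\rangle\|_2^2=-\int(\partial_e^2\log p_s)\,p_s
 \le\frac1s\Big(1-\frac1{1+sa}+\|\Theta_s\|_1\Big)\le a+s^{\kappa-1}+\|\mathsf k\|_2 .
\]
The function $G$ depends on a fixed finite number of such directions, and their
eigenvalues are bounded in $n$.
\end{proof}

\section{A priori estimates}\label{s:apriori}

For $\lambda\ge1$ and a probability measure $\pi$ on $H$ define
\[
 \cJ_\pi(F)=\int\big(|\nabla F|^2+\lambda(F-G)^2\big)\dd\pi,\qquad
 J(\pi)=\inf_{F\in\cC}\cJ_\pi(F).
\]
Suppose that $\cE_\pi$ is closable, with generator $L$. Then the minimiser in
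the domain of the closure is $F^*=\lambda(\lambda-L)^{-1}G$, and
\begin{equation}\label{eq:quadratic}
 \cJ_\pi(F)-J(\pi)=\cE_\pi(F-F^*)+\lambda\|F-F^*\|_{L^2(\pi)}^2 .
\end{equation}
When $\pi$ lives on $H_n$ we only use functions on $H_n$, which does not change
$J(\pi)$. If $\pi$ has a smooth positive density on $H_n$, the form is closable
and its domain contains all bounded smooth functions of finite energy.

Let $J_s$ be the value of $J$ at the law of $Y$, and let $F=F_s$ be the
minimiser. Write $\dv_sX=\dv X+\langle S,X\rangle$ and $L_s=\dv_s\nabla$. The
function $F$ is smooth, $|F|\le\|G\|_\infty$ and $L_sF=\lambda(F-G)$. Using $G$
as a competitor we get
\begin{equation}\label{eq:energy}
 \|\nabla F\|_2^2+\lambda^{-1}\|L_sF\|_2^2=J_s\lesssim1 .
\end{equation}
Constants in this section do not depend on $\lambda$ or $s$.

\begin{lemma}\label{l:L4}
We have $\|\nabla F\|_4^4\lesssim\lambda+\Omega_s$.
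\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(H_n)$ with $0\le\chi\le1$ and $|\nabla\chi|\le1$, and
put $X=\|\chi|\nabla F|^2\|_2$. Bochner's identity reads
\[
 |\nabla^2F|_{\rm HS}^2=\tfrac12L_s|\nabla F|^2-\langle\nabla F,\nabla L_sF\rangle
 +\nabla^2\log p_s(\nabla F,\nabla F).
\]
The second term on the right equals
$\lambda\langle\nabla F,\nabla G-\nabla F\rangle\le\lambda|\nabla G|^2/4$. We
integrate against $\chi^2p_s$. After an integration by parts the first term
contributes at most $2\|\chi\nabla^2F\|_2\|\nabla F\|_2$. By
Lemma~\ref{l:score} and~\eqref{eq:energy},
\[
 \|\chi\nabla^2F\|_2^2\lesssim\lambda+s^{\kappa-1}+\Omega_s^{1/2}X .
\]
On the other hand, since $F$ is bounded,
\[
 X^2=-\int F\,\dv_s\big(\chi^2|\nabla F|^2\nabla F\big)\,p_s
 \lesssim X\big(\|L_sF\|_2+\|\chi\nabla^2F\|_2+\|\nabla F\|_2\big).
\]
Therefore $X^2\lesssim\lambda+\Omega_s+\Omega_s^{1/2}X$, and so
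$X^2\lesssim\lambda+\Omega_s$. Now let $\chi\uparrow1$.
\end{proof}

\begin{lemma}\label{l:derivative}
We have $J_s-J(\nu)\lesssim s^\kappa+(\lambda s^{1+\kappa})^{1/2}$.
\end{lemma}

\begin{proof}
Let $\varphi_s$ be the density of $\sqrt sN$. Then
$(p_{s'}/p_s)(Y)=\E[(\varphi_{s'}/\varphi_s)(\sqrt sN)|Y]$. We expand in $s'$
and use that conditional expectations contract $L^2$. For $|s'/s-1|\le1/2$ this
gives
\[
 \Big\|\frac{p_{s'}}{p_s}-1-(s'-s)\frac{\Delta p_s}{2p_s}\Big\|_2\le C_n(s'/s-1)^2,
 \qquad \Big\|\frac{\Delta p_s}{p_s}\Big\|_2\le\frac{C_n}s .
\]
Let $e_s=|\nabla F_s|^2+\lambda(F_s-G)^2$. By Lemma~\ref{l:L4}, $\|e_s\|_2$ is
locally bounded in $s$. Moreover $J_{s'}\le\int e_sp_{s'}$, with equality at
$s'=s$. It follows that $s\mapsto J_s$ is locally Lipschitz on $(0,1]$, and
that $\dot J_s=\frac12\int e_s\Delta p_s$ for almost every $s$.

The equation $L_sF=\lambda(F-G)$ gives the pointwise identity
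\begin{align*}
 \frac{e_s\Delta p_s}{2p_s}
 &=\nabla^2\log p_s(\nabla F,\nabla F)+L_sF\,\langle S,\nabla G\rangle\\
 &\quad+\dv_s\big(\tfrac12e_sS-\langle S,\nabla F\rangle\nabla F\big).
\end{align*}
By Lemma~\ref{l:L4}, the vector field in the last term and all the other terms
are in $L^1(p_s)$. So the divergence integrates to zero. Lemmas~\ref{l:score}
and~\ref{l:L4} now yield
\[
 \dot J_s\lesssim s^{\kappa-1}+\Omega_s^{1/2}(\lambda+\Omega_s)^{1/2}
 +(\lambda\Omega_s)^{1/2}\lesssim\Omega_s+(\lambda\Omega_s)^{1/2}.
\]
We integrate this bound using~\eqref{eq:Omega} and the Cauchy--Schwarz
inequality. It remains to note that $\limsup_{s\to0}J_s\le J(\nu)$, as one sees
by testing with a fixed element of $\cC$.
\end{proof}

The next lemma is the main consequence. Its first part provides almost
minimisers which are regular uniformly in $n$. Its second part says that fast
oscillations around $G$ cannot lower the energy.

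\begin{lemma}\label{l:key}
\textup{(a)} For every $s\in(0,1]$ there is $\tilde F\in\cC$ such that
\[
 |\tilde F|+s^{1/2}|\nabla\tilde F|+s\|\nabla^2\tilde F\|\lesssim1,\qquad
 \cJ_\nu(\tilde F)-J(\nu)\lesssim\lambda s^\kappa .
\]
\textup{(b)} We have $\cE_\nu(G)-J(\nu)\lesssim\lambda^{-\kappa/2}$.
\end{lemma}

\begin{proof}
(a) Take $\tilde F=F_s*\varphi_s$. We obtain the bounds on its derivatives in a
unit direction by differentiating $\varphi_s$ and using $|F_s|\le\|G\|_\infty$.
They do not depend on the dimension. Since
$|G*\varphi_s-G|\lesssim\sqrt s$, Jensen's inequality gives
$\cJ_\nu(\tilde F)\le J_s+C\lambda\sqrt s$. Now apply Lemma~\ref{l:derivative}.

(b) By~\eqref{eq:Omega} there is $s\in[1/(2\lambda),1/\lambda]$ with
$\Omega_s\lesssim\lambda^{1-\kappa}$. By convexity,
\[
 J_s\ge\|\nabla G\|_2^2-2\int(F-G)L_sG\,p_s+\lambda\|F-G\|_2^2
 \ge\|\nabla G\|_2^2-\lambda^{-1}\|L_sG\|_2^2 .
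\]
Here $\|\nabla G\|_2^2=\cE_\nu(G)+O(\sqrt s)$, and
$\|L_sG\|_2^2\lesssim\Omega_s$ by Lemma~\ref{l:score}. We conclude again with
Lemma~\ref{l:derivative}.
\end{proof}

For ergodicity we also need a compactness estimate. Its proof is the usual
variance computation of stochastic localisation~\cite{CE}.

\begin{lemma}\label{l:compact}
Let $\mathcal L_s$ be the set of functions $H\to[-1,1]$ with Lipschitz constant
at most $s^{-1/2}$. If $|G|\le1$, there is $\Phi\in\mathcal L_s$ with
\[
 \|G-\Phi\|_{L^2(\nu)}^2\le e^{1/\kappa}s\big(\cE_\nu(G)+\sqrt K\big).
\]
\end{lemma}

\begin{proof}
Let $G_s(Y)=\E[G(u)|Y]$ and $v(s)=\E\Var(G(u)|Y)$. Both $p_s$ and $G_sp_s$
solve the heat equation $\partial_s=\frac12\Delta$, whence
$v'(s)=\|\nabla G_s\|_2^2$. Also $\nabla G_s=s^{-1}\Cov(G(u),u|Y)$, so that
$|\nabla G_s|^2\le s^{-1}(1+\Theta_s)\Var(G(u)|Y)$. Consequently
\[
 (v/s)'\le s^{\kappa-1}(v/s)+s^{-2}r_s .
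\]
Since $v(s)\le\E(G(u)-G(Y))^2$, we have $\limsup_{s\to0}v(s)/s\le\cE_\nu(G)$.
Gronwall's lemma bounds $v(s)$ by the right hand side of the claim. By Jensen's
inequality we can take $\Phi=G_s*\varphi_s$.
\end{proof}

\section{Wellposedness}\label{s:wp}

A probability measure $\nu$ on $H_n$ with smooth positive density $p$ has the
Langevin equation $\dd u=\nabla\log p(u)\,\dd t+\sqrt2\,P_n\dd W$. Its solution
does not explode, and its semigroup is the one associated with the closure of
$\cE_\nu$; see~\cite{FOT}. We write $\bP^\nu$ for the stationary law of $(u,W)$.
Thus $\bP_n=\bP^{\mu_n}$.

\begin{theorem}\label{th:stability}
Let $\nu_n$ be $K$-admissible measures on $H_n$, defined along a sequence
$n\to\infty$, which converge weakly in $H$ to $\nu$. Then $\bP^{\nu_n}$
converges weakly to a law $\bP^\nu$ which depends only on $\nu$. Statements
\textup{(i)} and \textup{(ii)} of Theorem~\ref{th:main} hold for $\nu$ and
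$\bP^\nu$. The $\sigma$-field of invariant sets of the limit semigroup is
purely atomic.
\end{theorem}

\begin{proof}
\emph{Step 1: the variational problems.} Fix $G$ and $\lambda$. Testing with a
fixed $F$ gives $\limsup J(\nu_n)\le J(\nu)$. Conversely, fix $s$ and let
$\tilde F_n$ be given by Lemma~\ref{l:key}(a). The functions
$|\nabla\tilde F_n|^2+\lambda(\tilde F_n-G)^2$ are bounded and Lipschitz on $H$
uniformly in $n$, and weak convergence is uniform on such families. Hence
\[
 J(\nu)\le\cJ_\nu(\tilde F_n)\le J(\nu_n)+C\lambda s^\kappa+o(1).
\]
Letting $n\to\infty$ and then $s\to0$ we obtain $J(\nu_n)\to J(\nu)$.

In particular Lemma~\ref{l:key}(b) holds for $\nu$. If $F_j\in\cC$ and
$F_j\to G$ in $L^2(\nu)$, then for every $\lambda\ge1$
\[
 \liminf_j\cE_\nu(F_j)\ge J(\nu)\ge\cE_\nu(G)-C\lambda^{-\kappa/2}.
\]
So $\cE_\nu$ is well defined on $\nu$-classes and lower semicontinuous on
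$\cC$, which means that it is closable. Let $L$ be the generator of the
closure, and $L^n$ that of $\cE_{\nu_n}$.

\emph{Step 2: the semigroups.} For $f_n\in L^2(\nu_n)$ and $f\in L^2(\nu)$,
write $f_n\rightsquigarrow f$ if for every $\delta>0$ there is $F\in\cC$ with
\[
 \|f-F\|_{L^2(\nu)}<\delta,\qquad \limsup_n\|f_n-F\|_{L^2(\nu_n)}<\delta .
\]
This relation is linear and stable under multiplication by elements of $\cC$,
and it implies convergence of the integrals. By Step~1, an almost minimiser
$F\in\cC$ of $\cJ_\nu$ is an almost minimiser of $\cJ_{\nu_n}$ for large $n$.
Then~\eqref{eq:quadratic} shows that
\begin{equation}\label{eq:resolvent}
 (\lambda-L^n)^{-1}G\rightsquigarrow(\lambda-L)^{-1}G,\qquad G\in\cC .
\end{equation}
The resolvents are uniformly bounded, so they preserve $\rightsquigarrow$. The
semigroups do too, because $e^{-tz}$ is a uniform limit on $[0,\infty)$ of
polynomials in $(1+z)^{-1}$. Therefore, for $G_i\in\cC$ and $t_i\ge0$,
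\begin{equation}\label{eq:fdd}
 \int G_0\,e^{t_1L^n}\big(G_1\cdots e^{t_jL^n}G_j\big)\dd\nu_n\longrightarrow
 \int G_0\,e^{t_1L}\big(G_1\cdots e^{t_jL}G_j\big)\dd\nu .
\end{equation}

\emph{Step 3: tightness.} Following Lyons and Zheng~\cite{LZ}, we subtract the
equations of $u$ and of its time reversal. For $g\in H$ this expresses
$\langle u(t)-u(0),g\rangle$ as a difference of two centred Gaussian variables
of variance at most $t|g|^2/2$. Comparing $u(t,x)$ with its average over an
interval of length $\delta$ we find
\[
 \|u(t,x)-u(0,x)\|_{L^{12}(\bP^{\nu_n})}\lesssim(t/\delta)^{1/2}+\delta^{1/3}.
\]
For $t\le1$ and $\delta=t^{3/5}$ this is of order $t^{1/5}$. Spatial increments
are controlled by admissibility, so Kolmogorov's criterion gives tightness.
By~\eqref{eq:fdd} the law of $u$ converges, and the limit satisfies~(i).

\emph{Step 4: the noise and the force.} Fix $T>0$ and a trigonometric
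polynomial $g$. Take $G(u)=\chi(\langle u,g\rangle)$, where
$\chi\in C_b^\infty(\R)$ is the identity on $[-r,r]$. Put
\[
 \mathcal M_t=\sqrt2\int_0^t\langle\nabla G(u),\dd W\rangle,\qquad
 F_n=\lambda(\lambda-L^n)^{-1}G .
\]
By tightness, $G(u(t))=\langle u(t),g\rangle$ and
$\mathcal M_t=\sqrt2\langle W_t,g\rangle$ for all $t\le T$, outside an event
whose probability tends to zero as $r\to\infty$, uniformly in $n$.
By~\eqref{eq:quadratic} and Lemma~\ref{l:key}(b),
\begin{equation}\label{eq:GF}
 \cE_{\nu_n}(G-F_n)+\lambda\|G-F_n\|_{L^2(\nu_n)}^2\lesssim\lambda^{-\kappa/2}.
\end{equation}
It\^o's formula for $F_n$ then gives
\begin{equation}\label{eq:ito}
 \E\Big|\mathcal M_t-F_n(u(t))+F_n(u(0))+\lambda\int_0^t(F_n-G)(u)\,\dd t'\Big|^2
 \lesssim t\lambda^{-\kappa/2}.
\end{equation}

First fix $t$ and take $\lambda$ large. By~\eqref{eq:resolvent} we may replace
$F_n$ in~\eqref{eq:ito} by a fixed $F\in\cC$, with an error which is as small
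as we wish for large $n$. So for every $\delta>0$ there is a continuous
functional $\Psi$ of $u|_{[0,t]}$ with
\[
 \limsup_n\bP^{\nu_n}\big(|\langle W_t,g\rangle-\Psi(u)|>\delta\big)\le\delta .
\]
Every limit point inherits this bound. Hence $W$ is the same adapted function
of $u$ under all limit points, and $\bP^{\nu_n}$ converges. The increments of
$W$ remain independent of the past of $u$ in the limit. Interlacing two
sequences shows that the limit depends only on $\nu$.

Next take $t\le1$ and $\lambda=1/t$. Then~\eqref{eq:GF} and~\eqref{eq:ito} give
\[
 \E\,|G(u(t))-G(u(0))-\mathcal M_t|^2\lesssim t^{1+\kappa/2}.
\]
By stationarity, the sum of the squared increments of $G(u)-\mathcal M$ over
the partition of $[0,T]$ into $m$ equal parts has mean $O(m^{-\kappa/2})$,
uniformly in $n$. Let $n$, $m$ and $r$ tend to infinity in this order. We find
that $\langle u-\sqrt2W,g\rangle$ has zero quadratic variation, in
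$\bP^\nu$-probability. This proves~(ii).

\emph{Step 5: invariant sets.} A Borel set $E$ is invariant if and only if
$\mathbf 1_E$ is in the domain of the closure and has zero energy.
Equivalently, there are $G_j\in\cC$ with
\begin{equation}\label{eq:invariant}
 |G_j|\le1,\qquad G_j\to\mathbf 1_E\ \text{ in }L^2(\nu),\qquad\cE_\nu(G_j)\to0 .
\end{equation}
The first condition is arranged by composing with $\sin(\pi\,\cdot/2)$. As in
Step~1, Lemma~\ref{l:compact} passes to the limit as a bound on the distance
from $G$ to $\mathcal L_s$ in $L^2(\nu)$. So the indicator of every invariant
set is within $C\sqrt s$ of $\mathcal L_s$. By the Arzel\`a--Ascoli theorem
$\mathcal L_s$ is compact in $L^2(\nu)$, and these indicators therefore form a
totally bounded set. This is impossible if the $\sigma$-field has a non-atomic
part.
\end{proof}

\section{Stochastic estimates}\label{s:stoch}

We use two standard facts on Gaussian measures; see~\cite{Bog}. The first is
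the zero--one law: an event which is invariant, up to null sets, under a dense
subspace of the Cameron--Martin space is trivial. The second is a consequence
of Nelson's hypercontractivity. Let $X_\beta$ be a superposition of the
variables $\exp(\beta\xi(h)-\frac12\beta^2\EE\xi(h)^2)$, with deterministic
coefficients in a Hilbert space. The Ornstein--Uhlenbeck semigroup acts on
$X_\beta$ by rescaling $\beta$, and so
\begin{equation}\label{eq:hyper}
 \|X_\beta\|_{L^p(\PP)}\le\|X_{\beta\sqrt{p-1}}\|_{L^2(\PP)},\qquad p\ge2 .
\end{equation}

\subsection{Overlaps}

From~\eqref{eq:R} we get $|\nabla^jR_\varepsilon|\lesssim\varepsilon^{-\alpha-j}$.
Moreover, if $X$ is a Gaussian vector in $\R^d$ with any mean and covariance
$v\,\mathrm{Id}$, $v\le1$, then
\begin{equation}\label{eq:Rbound}
 0\le\E R_\varepsilon(X)\le\int|\hat\psi(\varepsilon\omega)|^2e^{-v|\omega|^2/2}\fm(\dd\omega)
 \lesssim(v+1/n)^{-\alpha/2}.
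\end{equation}
For two paths $\zeta,\zeta'$ and an interval $I$ put
\[
 \mathsf R(x)=R_\varepsilon\big(\zeta_{\lceil nx\rceil}-\zeta'_{\lceil nx\rceil}\big),
 \qquad\Lambda_I=\int_I\mathsf R(x)\,\dd x .
\]
We allow $s=\infty$ below, with $\gamma_{n,\infty}=\gamma_n$.

\begin{lemma}\label{l:overlap}
Let $0\le k<l\le n$ with $l-k\le C_0n\sqrt s$. Let $\zeta,\zeta'$ be independent
with law $\gamma_{n,s}$, conditioned to take the same prescribed values at the
sites $k$ and $l$. Then for $k/n=x_0<x_1<\dots<x_j<l/n$,
\begin{equation}\label{eq:overlap}
 \E\prod_{i=1}^j\mathsf R(x_i)\le
 C^j\prod_{i=1}^j\big[(x_i-x_{i-1})^{-\alpha/2}+(l/n-x_i)^{-\alpha/2}\big].
\end{equation}
For every interval $I\subset[k/n,l/n]$ we have
$\E\Lambda_I^j\le j!\,(C|I|^{1-\alpha/2})^j$. The constant $C$ depends only on
$C_0$, $R$ and $\psi$.
\end{lemma}

\begin{proof}
The difference $\zeta-\zeta'$ is a Gaussian Markov chain which vanishes at $k$
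and $l$. On any lattice subinterval of $[k,l]$ the Dirichlet Laplacian $A'$
satisfies $A'+1/s\le(1+C_0^2)A'$, by Poincar\'e's inequality. So conditional
variances are bounded below by a multiple of those of a Brownian bridge. With
$k_i=\lceil nx_i\rceil$, the variance at $k_i$ given the chain up to $k_{i-1}$
is thus at least $c\min(k_i-k_{i-1},l-k_i)/n$. Successive conditioning
and~\eqref{eq:Rbound} give~\eqref{eq:overlap}. For the last claim, integrate
over $x_j,\dots,x_1\in I$ in this order.
\end{proof}

We apply this with $s=\infty$, $k=0$ and $l=n$, split $[0,1]$ into short
intervals and use H\"older's inequality. Writing $\Lambda=\Lambda_{[0,1]}$, we
obtain
\begin{equation}\label{eq:expmom}
 \sup_n\int e^{c\Lambda}\,\dd\gamma_n^{\otimes2}<\infty\qquad\text{for every }c>0 .
\end{equation}

\subsection{The polymer measure}

The next lemma adapts the chaos argument of~\cite{AKQ1,AKQ2} to our
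regularisation. For $f\in C_c^\infty((0,1)\times\R^d)$, let $\xi+f$ denote the
Cameron--Martin shift $h\mapsto\xi(h)+\EE[\xi(f)\xi(h)]$, and put
\[
 \mathsf e_f(u)=\exp\Big(\beta\int_0^1(R*f)(x,u(x))\,\dd x\Big).
\]
The convolution is in $y$. By~\eqref{eq:R} it is bounded and Lipschitz.

\begin{lemma}\label{l:polymer}
The measures $M_n=\rho_n\gamma_n$ converge weakly in $H$, in probability, to a
measure $M=M^\xi$ which does not depend on $\psi$ or $(\varepsilon_n)$. Its mass
$Z$ has all moments and is almost surely positive. Moreover
\begin{equation}\label{eq:means}
 \EE M=\gamma,\qquad\EE M^{\otimes j}\ge\gamma^{\otimes j},\qquad
 \EE M^{\otimes2}\ll\gamma^{\otimes2},
\end{equation}
and for each $f$ we have $M^{\xi+f}=\mathsf e_fM^\xi$ almost surely.
\end{lemma}

\begin{proof}
We have $\EE[\rho_n(\zeta)\rho_n(\zeta')]=e^{\beta^2\Lambda}$.
By~\eqref{eq:hyper} and~\eqref{eq:expmom}, $Z_n$ is bounded in every $L^p$.
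Let $G=e^{i\langle g,\cdot\rangle}$ with $g$ a trigonometric polynomial. Then
$M_n(G)=\sum_j\beta^jI_j(K_n^j)/j!$, where $I_j$ are the multiple Wiener
integrals. After Fourier transform in $y$ the kernels are
\[
 K_n^j(x,\omega)=\prod_{l=1}^j\hat\psi(\varepsilon\omega_l)
 \int G(u)\,e^{-i\sum_l\omega_l\cdot u_{\lceil nx_l\rceil}}\gamma_n(\dd u),
\]
regarded as elements of $L^2((\dd x\otimes\fm)^{\otimes j})$. They converge
pointwise to $\int G(u)e^{-i\sum_l\omega_l\cdot u(x_l)}\gamma(\dd u)$.

Where the points $0,x_1,\dots,x_j,1$ are $\delta$-separated, the formula for
Gaussian characteristic functions bounds $|K_n^j|$ by
$Ce^{-c_\delta|\omega|^2}$ for large $n$. Dominated convergence applies there.
Since $R_\varepsilon\ge0$, we have for all $x$
\[
 \int|K_n^j(x,\omega)|^2\,\fm^{\otimes j}(\dd\omega)\le\E\prod_l\mathsf R(x_l).
\]
By~\eqref{eq:overlap} the remaining region therefore contributes $o(1)$ as
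$\delta\to0$, uniformly in $n$. So each kernel converges in norm. As
$\|K_n^j\|^2\le\E\Lambda^j$, the tail of the series is uniformly small
by~\eqref{eq:expmom}. Hence $M_n(G)$ converges in $L^2(\PP)$, to a limit which
does not depend on the regularisation.

Since $\EE M_n=\gamma_n$, with high probability $M_n$ lies in a fixed weakly
compact set of the form $\{\pi:\pi(1+\|u\|_{C^{1/3}})\le C\}$. Countably many of
the functions $G$ determine the topology of such a set. Thus $M_n$ converges in
probability.

The first two relations in~\eqref{eq:means} hold for $M_n$ and $\gamma_n$,
because $R_\varepsilon\ge0$, and they pass to the limit by uniform
integrability. So does the bound
$\EE M_n^{\otimes2}(\Phi)\lesssim\|\Phi\|_{L^2(\gamma_n^{\otimes2})}$ for
bounded continuous $\Phi$, which gives the third.

The shift by $f$ multiplies $\rho_n(u)$ by
$\mathsf e_f(u)+O(\varepsilon+n^{-1/3}\|u\|_{C^{1/3}})$. Cameron--Martin shifts
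preserve convergence in probability, so $M^{\xi+f}=\mathsf e_fM^\xi$. In
particular $\{Z=0\}$ is invariant under these shifts. Since $\EE Z=1$, the
zero--one law shows that it is a null event.
\end{proof}

Thus $\mu_n\to\mu:=M/Z$ in probability. For white noise the limit kernels are
those which define the continuum polymer in~\cite{AKQ1}.

\subsection{The template}

\begin{theorem}\label{th:template}
There is $n_0$ such that $\sup_{n\ge n_0}\EE[Z_n\mathsf K(\mu_n)]<\infty$.
\end{theorem}

\begin{proof}
The first term of $\mathsf K$ is controlled because $\EE M_n=\gamma_n$. Let
$\widetilde\PP$ be the law under which $(\xi,u)$ has distribution
$\rho_n(u)\PP(\dd\xi)\gamma_n(\dd u)$ and $N$ is an independent standard
Gaussian. It suffices to prove that
\begin{equation}\label{eq:goal}
 \EE[Z_nr_s^2]=\widetilde\EE(\Theta_s-s^\kappa)_+^2\lesssim s^4 .
\end{equation}
By~\eqref{eq:crude} we have $\widetilde\EE\Theta_s^4\lesssim s^{-4}$. So we may
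assume that $s$ is small, and it is enough to show that
$\widetilde\PP(\Theta_s>s^\kappa)\lesssim s^{12}$. In the first three steps the
profile $\eta$ is frozen.

\emph{Step 1: blocks.} Define $\sigma>0$ by $2\cosh\sigma=2+1/(n^2s)$. Under
$\gamma_{n,s}$ the $d$ components of $\zeta$ are independent Markov chains with
covariance
\[
 \frac{\sinh(\sigma k)\sinh(\sigma(n-l))}{n\sinh\sigma\,\sinh(\sigma n)},\qquad k\le l .
\]
Their variances are at most $\min(ns,\sqrt s)$, and their correlations are at
most $e^{-\sigma(l-k)}$. Also $1/\sigma\lesssim\max(1,n\sqrt s)$. Let
$m=\lceil C_1\max(1,n\sqrt s)\rceil$, with $C_1\ge1$ a constant so large that
$e^{-\sigma m}\le1/200$. For large $n$ and small $s$ we can choose
\[
 0=k_0<\dots<k_B=n,\qquad m\le k_b-k_{b-1}\le2m .
\]
Then $B\le s^{-1/2}$. Block $b$ is the set of sites in $(k_{b-1},k_b]$. Let
$z_b\in H_n$ be equal to $s^{-1/2}\zeta$ on this block and to zero at the other
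sites. It is Gaussian with $\E|z_b|^2\lesssim1$, so all its moments are bounded.

Let $\pi_b$ be the law of $\zeta_{k_b}$. For a functional $\Xi$ of the path on
block $b$, define $T_b[\Xi]:L^2(\pi_b)\to L^2(\pi_{b-1})$ by
\[
 T_b[\Xi]\phi(y)=\E\big[\Xi\,\phi(\zeta_{k_b})\,\big|\,\zeta_{k_{b-1}}=y\big].
\]
The spaces $L^2(\pi_0)$ and $L^2(\pi_B)$ are one dimensional. By the Markov
property, $\E\prod_b\Xi_b=T_1[\Xi_1]\cdots T_B[\Xi_B]$.

The law of the two endpoints of block $b$ has a density $\mathsf h_b$ with
respect to $\pi_{b-1}\otimes\pi_b$. It is a Mehler kernel with correlation at
most $1/200$. Hence it is bounded in $L^3(\pi_{b-1}\otimes\pi_b)$, and
$\|T_b[1]-\Pi_b\|\le1/200$, where $\Pi_b\phi=\int\phi\,\dd\pi_b$. Let
$\varpi_b=\mathsf h_b^2\,\pi_{b-1}\otimes\pi_b$, and let $\E_{y,y'}$ be the
expectation given the two endpoints. Bounding the operator norm by the
Hilbert--Schmidt norm, and using Cauchy--Schwarz for the second estimate, we get
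\begin{equation}\label{eq:HS}
 \|T_b[\Xi]\|^2\le\int|\E_{y,y'}\Xi|^2\,\dd\varpi_b,\qquad
 \int\E_{y,y'}|z_b|^q\,\dd\varpi_b\le C_q\quad(q\ge0).
\end{equation}

\emph{Step 2: one block.} Let $\rho^b$ be the part of the
product~\eqref{eq:rho} which belongs to block $b$. Set
\[
 w_b(\zeta)=\begin{cases}\rho^b(\eta+\zeta)&\text{if }n\sqrt s\ge1,\\
 \rho^b(\eta+\zeta)/\rho^b(\eta)&\text{if }n\sqrt s<1 .\end{cases}
\]
In both cases $\nu_s^\eta\propto\prod_bw_b\cdot\gamma_{n,s}$. Define
\[
 D_b(\eta)^2=\sum_{i=0}^2\int\big|\E_{y,y'}[(w_b-1)z_b^{\otimes i}]\big|^2\dd\varpi_b .
\]
We claim that for every $p\ge2$ and $s\le s_0(p)$, uniformly in $\eta$,
\begin{equation}\label{eq:D}
 \|D_b(\eta)\|_{L^p(\PP)}\le C_ps^{2\kappa},\qquad
 \|\E\rho^b(\eta+\zeta)\|_{L^2(\PP)}\lesssim1 .
\end{equation}

Suppose first that $n\sqrt s\ge1$. The interval $I=[k_{b-1}/n,k_b/n]$ has length
$O(\sqrt s)$, so Lemma~\ref{l:overlap} gives
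$\E_{y,y'}\Lambda_I^j\le j!\,(Cs^{4\kappa})^j$. With $c=(p-1)\beta^2$ and $s$
small this implies $\E_{y,y'}(e^{c\Lambda_I}-1)^2\lesssim s^{8\kappa}$. The
profile $\eta$ cancels in the overlap of two paths. So~\eqref{eq:hyper} and
Cauchy--Schwarz give
\begin{align*}
 \big\|\E_{y,y'}[(w_b-1)z_b^{\otimes i}]\big\|_{L^p(\PP)}^2
 &\le\E_{y,y'}\big[(e^{c\Lambda_I}-1)\langle z_b,z_b'\rangle^i\big]\\
 &\lesssim s^{4\kappa}\,\E_{y,y'}|z_b|^{2i}.
\end{align*}
Both bounds in~\eqref{eq:D} follow from Minkowski's inequality
and~\eqref{eq:HS}.

Suppose now that $n\sqrt s<1$. Then the block has a bounded number of sites.
Since $R_\varepsilon(0)\lesssim n$, the second bound in~\eqref{eq:D} holds. For
fixed $\zeta$, the variable $\log w_b$ is centred Gaussian with variance
\[
 \frac{2\beta^2}n\sum_{k_{b-1}<k\le k_b}\big(R_\varepsilon(0)-R_\varepsilon(\zeta_k)\big)
 \lesssim\min\big(1,\varepsilon^{-\alpha-2}s|z_b|^2\big).
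\]
As $\varepsilon^{-2}\le n<s^{-1/2}$, we have
$\varepsilon^{-\alpha-2}s\le s^{4\kappa}$. Hence
$\|w_b-1\|_{L^p(\PP)}\lesssim s^{2\kappa}|z_b|$, and we conclude as before.

\emph{Step 3: the covariance.} Let $D=\max_bD_b$. We claim that
\begin{equation}\label{eq:ThetaD}
 D(\eta)\le1/200\quad\Longrightarrow\quad\Theta_s(\eta)\lesssim D(\eta).
\end{equation}
Take $g\in H_n$, let $g^b$ be its restriction to block $b$, and put
$X_b=\langle z_b,g^b\rangle$. Then $s^{-1/2}\langle\zeta,g\rangle=\sum_bX_b$.
By~\eqref{eq:HS}, for $i=0,1,2$,
\[
 \|T_b[X_b^i]\|\lesssim|g^b|^i,\qquad\|T_b[w_bX_b^i]-T_b[X_b^i]\|\le D|g^b|^i .
\]
Let $\mathsf Z(T)=T_1\cdots T_B$, and let $\partial_b$ be the derivative with
respect to $T_b$. With all derivatives evaluated at $T_a=T_a[w_a]$, we have
under $\nu_s^\eta$
\begin{align*}
 \Cov(X_b,X_c)&=\partial_b\partial_c\log\mathsf Z\,\big(T_b[w_bX_b],T_c[w_cX_c]\big),
 \qquad b\ne c,\\
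 \Var X_b&=\partial_b\log\mathsf Z\,\big(T_b[w_bX_b^2]\big)
 -\big(\partial_b\log\mathsf Z\,(T_b[w_bX_b])\big)^2 .
\end{align*}
The same formulas with $w=1$ hold under $\gamma_{n,s}$. Both families of
operators are within $1/100$ of $(\Pi_b)$, so Lemma~\ref{l:products} applies.
It shows that the two values of $\Cov(X_b,X_c)$ differ by at most
$CD\,2^{-|b-c|}|g^b||g^c|$. Summing over $b$ and $c$ gives
\[
 \big|\big\langle g,(s^{-1}\Gamma_s(\eta)-(1+sA_n)^{-1})g\big\rangle\big|\lesssim D|g|^2,
\]
which proves~\eqref{eq:ThetaD}.

\emph{Step 4: substitution of the profile.} Write $u=\eta_s+\zeta$ as
in~\eqref{eq:eta}. Before we weight by $\rho_n$, the variables $\xi$, $\eta_s$
and $\zeta$ are independent, and $\zeta$ has law $\gamma_{n,s}$. The variable
$D_b(\eta)$ involves only the fields $V_k$ of block $b$. The weights of the
other blocks are independent of these fields and have mean one. Therefore,
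by~\eqref{eq:D} and Cauchy--Schwarz,
\[
 \widetilde\EE D_b(\eta_s)^p\le\sup_\eta\EE\big[D_b(\eta)^p\,\E\rho^b(\eta+\zeta)\big]
 \le C_ps^{2\kappa p}.
\]
By~\eqref{eq:ThetaD} and a union bound, for a small constant $c>0$,
\[
 \widetilde\PP(\Theta_s>s^\kappa)\le\widetilde\PP\big(D(\eta_s)>cs^\kappa\big)
 \le C_ps^{\kappa p-1/2}.
\]
Choosing $p=13/\kappa$ gives~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}, except for \textup{(iii)}]
By Lemma~\ref{l:polymer} and Theorem~\ref{th:template}, the variables
$\mathsf K(\mu_n)$ are bounded in probability. Every subsequence has a further
subsequence along which $M_n\to M$ almost surely. Along it,
$\liminf\mathsf K(\mu_n)<\infty$ almost surely, by Fatou's lemma. So
Theorem~\ref{th:stability} applies along a measurable random subsequence. It
defines $\bP=\bP^\mu$, which satisfies (i) and~(ii). Let $\operatorname{dist}$
be a metric for weak convergence. The same theorem shows that for every $K$
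\[
 \mathbf 1_{\{\mathsf K(\mu_n)\le K\}}\operatorname{dist}(\bP_n,\bP)\to0
\]
almost surely along the deterministic subsequence. Letting $K\to\infty$ gives
convergence in probability.
\end{proof}

\section{Ergodicity}\label{s:erg}

By Theorem~\ref{th:stability}, $H$ splits up to a $\mu$-null set into countably
many atoms $E_i$ of the invariant $\sigma$-field. To prove
Theorem~\ref{th:main}(iii) we have to show that there is only one. Put
\[
 q^\xi(u,u')=\sum_i\mathbf 1_{E_i}(u)\mathbf 1_{E_i}(u').
\]
As $t\to\infty$, the law of $(u(0),u(t))$ converges to a measure with density
$\sum_i\mu(E_i)^{-1}\mathbf 1_{E_i\times E_i}$ with respect to
$\mu^{\otimes2}$. Hence $q^\xi$ has a jointly measurable version.

Condition~\eqref{eq:invariant} makes sense for any finite measure. It is
unchanged if we multiply the measure by a function which is bounded above and
away from zero. It is also unchanged if we multiply by
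$e^{\langle g,u\rangle}$, where $g$ is a trigonometric polynomial, provided the
new measure is finite. To see this, replace $G_j$ by
$G_j\,\chi(\langle g,u\rangle/r)$ with $\chi$ a smooth cutoff, and let
$j\to\infty$ and then $r\to\infty$. Finally, the condition is covariant under
translation by trigonometric polynomials.

\begin{lemma}\label{l:q}
There is a deterministic Borel function $q$ on $H^2$ such that, almost surely,
$q^\xi=q$ holds $M^{\otimes2}$-almost everywhere. For every trigonometric
polynomial $h$ we have $q(u-h,u'-h)=q(u,u')$ for $\gamma^{\otimes2}$-almost all
$(u,u')$.
\end{lemma}

\begin{proof}
The variables $\mathsf X_f=\exp(\xi(f)-\frac12\EE\xi(f)^2)$ span a dense
subspace of $L^2(\PP)$. Let $\Sigma^\xi=q^\xi M^{\otimes2}$. By
Lemma~\ref{l:polymer} and the remarks above, $M^{\xi+f}$ and $M^\xi$ have the
same invariant sets. So $\Sigma^{\xi+f}=\mathsf e_f^{\otimes2}\Sigma^\xi$, and
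the Cameron--Martin formula gives
\[
 \EE[\mathsf X_f\Sigma(\Phi)]=(\EE\Sigma)\big(\mathsf e_f^{\otimes2}\Phi\big)
\]
for bounded $\Phi$. Let $q\in[0,1]$ be the density of $\EE\Sigma$ with respect
to $\EE M^{\otimes2}$. The measure $qM^{\otimes2}$ satisfies the same identity
and has the same mean. Hence it equals $\Sigma$ almost surely.

For the second claim let $f_h(x,y)=f(x,y-h(x))$ and $\xi^h(f)=\xi(f_h)$. The
field $\xi^h$ has the law of $\xi$. Let
$\mathsf D_h(u)=\exp(-\langle h'',u\rangle-|h'|^2/2)$ be the density with
respect to $\gamma$ of its translate by $h$. For $G$ bounded with bounded
support,
\[
 M^{\xi^h}(G)=M^\xi\big(G(\cdot-h)\,\mathsf D_h\big)\qquad\text{almost surely}.
\]
Indeed $\mathsf e_{f_h}=\mathsf e_f(\cdot-h)$, so by Lemma~\ref{l:polymer} both
sides have scalar product $\gamma(G\mathsf e_f)$ with $\mathsf X_{f_h}$. Thus
the atoms for $\xi^h$ are the sets $E_i-h$. Applying the first claim to $\xi$
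and to $\xi^h$, we find that almost surely $q(u-h,u'-h)=q(u,u')$ holds
$M^{\otimes2}$-almost everywhere. Now use
$\EE M^{\otimes2}\ge\gamma^{\otimes2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}\textup{(iii)}]
The function $q^\xi$ takes the values $0$ and $1$, and satisfies
\[
 q^\xi(u_0,u)\big(q^\xi(u,u')-q^\xi(u_0,u')\big)=0 .
\]
By Lemma~\ref{l:q} and~\eqref{eq:means}, $q$ has the same properties
$\gamma^{\otimes3}$-almost everywhere. It does not vanish
$\gamma^{\otimes2}$-almost everywhere, since $\Sigma\ne0$ and
$\EE M^{\otimes2}\ll\gamma^{\otimes2}$. By Fubini's theorem we can choose $u_0$
such that $E=\{q(u_0,\cdot)=1\}$ has $\gamma(E)>0$ and
\[
 q(u,u')=\mathbf 1_E(u')\qquad\text{for $\gamma^{\otimes2}$-almost all }(u,u')\in E\times H .
\]
By Lemma~\ref{l:q} the set $E+h$ has the same property, for every trigonometric
polynomial $h$. So $E$ and $E+h$ are either equal or disjoint, up to null sets.
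The function $\theta\mapsto\gamma(E\cap(E+\theta h))$ is continuous and takes
only the values $0$ and $\gamma(E)$. Hence $E+h=E$ up to a null set, and the
zero--one law gives $\gamma(E)=1$. Thus $q=1$ almost everywhere for
$\gamma^{\otimes2}$, and by~\eqref{eq:means} almost surely also for
$M^{\otimes2}$. There is a single atom.
\end{proof}

\appendix
\section{Products of transfer operators}\label{app}

Let $\pi_0,\dots,\pi_B$ be probability measures, with $\pi_0$ and $\pi_B$ point
masses, and let $\Pi_b\phi=\int\phi\,\dd\pi_b$. We consider families $T=(T_b)$
of bounded operators $T_b:L^2(\pi_b;\mathbb C)\to L^2(\pi_{b-1};\mathbb C)$,
with the norm $\max_b\|T_b\|$. Let $\mathcal U_r$ be the open ball of radius $r$
around $(\Pi_b)$, and let $\mathsf Z(T)=T_1\cdots T_B\in\mathbb C$.

\begin{lemma}\label{l:products}
The function $\mathsf Z$ does not vanish on $\mathcal U_{1/10}$. On
$\mathcal U_{1/80}$ the linear forms $\partial_b\log\mathsf Z$ and the bilinear
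forms $2^{|b-c|}\partial_b\partial_c\log\mathsf Z$, $b\ne c$, are bounded and
Lipschitz in $T$, with universal constants.
\end{lemma}

\begin{proof}
Write $T_b=\Pi_b+Q_b$. Call $\phi\in L^2(\pi_b)$ normalised if it has integral
one and norm at most two. For such $\phi$ and $T\in\mathcal U_{1/10}$ we have
$T_b\phi=1+Q_b\phi$ with $\|Q_b\phi\|\le1/5$. So $T_b\phi$ is a non-zero
multiple of a normalised function. The same holds for the transposed operators.
Hence
\[
 \mathsf Z(T)=c\int\phi'\,T_b\phi\,\dd\pi_{b-1}=c\Big(1+\int\phi'\,Q_b\phi\,\dd\pi_{b-1}\Big),
\]
where $c\ne0$ and the normalised functions $\phi,\phi'$ do not depend on $T_b$.
The last bracket has modulus at least $3/5$. Thus $\mathsf Z\ne0$ and
$\|\partial_b\log\mathsf Z\|\le7$. Cauchy's estimate gives
$\|\partial_b\partial_c\log\mathsf Z\|\le140$ on $\mathcal U_{1/20}$.

Let $b<c$ and $T\in\mathcal U_{1/40}$. For each $a$ with $b<a<c$, replace $Q_a$
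by $\theta_aQ_a$, where $\theta_a\in\mathbb C$ and $|\theta_a|\le2$. If
$\theta_a=0$, then $\mathsf Z$ is a function of $T_1,\dots,T_{a-1}$ times a
function of $T_{a+1},\dots,T_B$, and the mixed derivative vanishes. That
derivative is therefore a holomorphic function divisible by $\prod_a\theta_a$.
By the maximum principle, its norm at $\theta_a\equiv1$ is at most
$140\cdot2^{-(c-b-1)}$. The Lipschitz bounds on $\mathcal U_{1/80}$ follow from
Cauchy's estimate along complex lines.
\end{proof}

\end{document}
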